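# Growth spectra of special hyperbolic groups and rank-one lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a virtually compact special hyperbolic group $G$ act geometrically on a hyperbolic space. We prove that every number between $0$ and the growth rate of $G$ is the growth rate of a subgroup, and that quasiconvex subgroups give a dense set of rates. This answers a question of Coulon, Louvaris, Wise and Yehuda. Every intermediate rate also occurs in large arithmetic lattices of rank one. We deduce that every number in $[0,n-1]$ is the Hausdorff dimension of the limit set of a convex-cocompact Kleinian group in $\mathbb H^n$. We also construct hyperbolic groups whose growth spectra have arbitrarily many gaps.

## 1. Introduction

Let $G$ act properly by isometries on a proper geodesic hyperbolic space $X$ with base point $o$, and put $|g|=d(o,go)$. The *growth rate*, or critical exponent, of $H\le G$ is
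$$\omega_H=\omega(H)=\limsup_{r\to\infty}\tfrac1r\log\#\{g\in H:|g|\le r\}.$$
It is unchanged by conjugation and by passing to a subgroup of finite index.

The *growth spectrum* is $\operatorname{Spec}(G)=\{\omega_H:H\le G\}$. It is *full* if it equals $[0,\omega_G]$. A *gap* is a component of $[0,\omega_G]\setminus\overline{\operatorname{Spec}(G)}$. *Growth density* holds if the rates of finitely generated subgroups are dense in $[0,\omega_G]$. The action is *convex-cocompact* if $G$ is finitely generated and the orbit map is a quasi-isometric embedding.

### Previous results

Growth density for free groups with their standard metric is due to Louvaris, Wise and Yehuda [LWY]; see also Timár [T]. Coulon, Louvaris, Wise and Yehuda [CLWY] proved that the spectrum is full for convex-cocompact actions of free groups and surface groups. Their Theorem B gives the lower half of the spectrum in general:

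> **(LH)** If $G$ is non-elementary, then $[0,\omega_G/2]\subset\operatorname{Spec}(G)$, and the rates of convex-cocompact free subgroups are dense in this interval.

Bowen [B1] obtained growth density for lattices in $\operatorname{Isom}(\mathbb H^3)$, again using free subgroups. Free subgroups cannot suffice in general: in even dimensions $n\ge4$ their rates are bounded away from $n-1$ [B2].

Near the top of the spectrum, property (T) forces a gap [Cor, CDS]. Li and Wise [LW] showed that special cube complexes have no gap at the top. Dey and Liu [DL] showed the same for discrete subgroups of $PU(2,1)$ and $PU(3,1)$.

The authors of [CLWY] ask whether growth density holds for compact special (relatively) hyperbolic groups (Problem 1.2) and for hyperbolic $n$-manifolds (Problem 1.3). They also ask whether several gaps can occur (§1.1), and whether growth density depends on the generators (Problem 1.5).

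### New results

We write RAAG for a finitely generated right-angled Artin group. A group is *large* if a finite-index subgroup maps onto the free group $F_2$.

**Theorem A.** *Let $G$ be a non-elementary hyperbolic group acting convex-cocompactly on $X$, for example on any of its Cayley graphs.*

1. *If $G$ virtually embeds in a RAAG, then $\operatorname{Spec}(G)=[0,\omega_G]$ and growth density holds.*
2. *If $G$ is virtually compact special, then in addition the rates of quasiconvex subgroups are dense in $[0,\omega_G]$.*

By [A, HW], both parts apply to every non-elementary hyperbolic group that acts geometrically on a CAT(0) cube complex.

**Theorem B.** *Let $G$ be a lattice, uniform or not, acting on a rank-one symmetric space of noncompact type. Suppose that $G$ virtually embeds in a RAAG, or that $G$ is arithmetic and large. Then $\operatorname{Spec}(G)=[0,\omega_G]$ and growth density holds.*

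This covers all finite-volume hyperbolic 3-manifolds [A, W]. In every dimension it covers the arithmetic lattices defined by quadratic forms, such as $SO(n,1;\mathbb Z)$, since these are large [Lu].

The compact arithmetic ball quotients of Livné and Deraux that map onto hyperbolic curves [De] give large arithmetic lattices in $PU(2,1)$ and $PU(3,1)$. Hence, with curvature in $[-4,-1]$, *every number in $[0,2n]$ is the critical exponent of a discrete subgroup of $PU(n,1)$ for $n=2,3$.*

**Theorem C.** *For every $n\ge2$ and $s\in[0,n-1]$, some convex-cocompact subgroup of $\operatorname{Isom}(\mathbb H^n)$ has a limit set of Hausdorff dimension exactly $s$.*

This was known for $n\le3$; see [B1, Remark 1].

**Theorem D.** *For every $k\ge1$ there is a hyperbolic group with finite generating sets $S$ and $S'$ such that the spectrum for $S$ has at least $k$ gaps, while growth density holds for $S'$.*

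In contrast, for hyperbolic groups the existence of a gap at the top is independent of the generators [SY].

We do not treat word metrics on relatively hyperbolic groups, or lattices satisfying neither hypothesis of Theorem B.

### Method

We adapt the approach to dimension spectra of continued fractions used by Chousionis, Leykekhman and Urbański [CLU], which builds on Kesseböhmer–Zhu [KZ] and Falk–Nussbaum [FN]. There a prescribed dimension is reached by accepting or rejecting digits one at a time. This works when one digit has less effect than the remaining tail. Spectral radii are bounded using positive test functions.

Our digits are edges of graphs of large girth, a device used for free groups in [CLWY, T]. The length comparison used in [CLWY] does not extend to our subgroups, which may be distorted or infinitely generated. We control a digit instead by applying a positive test function on each cell of a random partition (Proposition 2.2). This is a form of IMS localization. Its one-cell case is a known cogrowth estimate; compare [CDS, Appendix B] and [SY].

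## 2. Localization of growth

Let $(Z,d)$ be a proper metric space with base point $o$ and Borel measure $m$. Balls are closed, and $(x|y)_w$ is the Gromov product. Assume the following for some $c\ge1$ and $h>0$.

- **(Z1)** $(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-c$ for all $x,y,z,w$.
- **(Z2)** Any $x,y$ are the endpoints of a map $\gamma:[0,d(x,y)]\to Z$ with $\big|d(\gamma(a),\gamma(b))-|a-b|\big|\le c$.
- **(Z3)** $m(B(x,r))\le ce^{hr}$ and $m(B(x,1))\ge1/c$ for all $x$ and $r\ge0$.

Let $G$ act freely and properly on $Z$ by measure-preserving isometries. Then $\omega_G\le h$ by (Z3). For $H\le G$ put
$$\hat\omega(H)=\max\{\omega_H,h/2\}.$$
In this section $C$ denotes constants depending only on $c$ and $h$, and $\ell>c+2$ is an integer.

**Lemma 2.1.** *For $h/2\le t\le2h$ and $x,p\in Z$,*
$$\int_{B(x,\ell)}e^{-td(y,p)}\,dm(y)\le C\ell^2e^{t\ell}e^{-td(x,p)}.$$

*Proof.* Let $\gamma$ join $x$ to $p$ as in (Z2). For $y\in B(x,\ell)$ put
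$$j=\lfloor(y|p)_x\rfloor,\qquad i=\lfloor d(x,y)-(y|p)_x\rfloor.$$
Then $i,j\ge0$, $i+j\le\ell$, and $d(y,p)\ge d(x,p)+i-j-1$.

Since $(\gamma(j)|p)_x\ge j-c$, (Z1) gives $(y|\gamma(j))_x\ge j-2c$. Hence $d(y,\gamma(j))\le i+2+5c$, and the points with given $(i,j)$ have measure at most $Ce^{hi}$. The integral is therefore at most
$$Ce^{-td(x,p)}\sum_{i+j\le\ell}e^{(h-t)i+tj}.$$
The claim follows because $h-t\le t$. ∎

A *random $H$-partition* is a random variable with finitely many values, each a partition into countably many Borel cells that are permuted by $H$. It has *rate at most $a$* if the stabilizer in $H$ of every cell has growth rate at most $a$.

**Proposition 2.2.** *Let $H\le G$ and $a\ge h/2$. Suppose $Z$ has a random $H$-partition of rate at most $a$ in which any two points at distance at most $\ell$ share a cell with probability at least $1/2$. Then*
$$\omega_H\le a+\varepsilon_\ell,\qquad\text{where }\varepsilon_\ell=C\ell^{-1}\log\ell.$$

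*Proof.* We may assume $a\le h$. Identify functions on $H\backslash Z$ with $H$-invariant functions on $Z$. The formula
$$Mu(x)=\int_{B(x,\ell)}u\,dm$$
defines a bounded self-adjoint operator on $L^2(H\backslash Z)$. For a value $\mathcal P$ of the partition, define $M_{\mathcal P}$ in the same way, integrating only over the part of $B(x,\ell)$ in the cell of $x$. Its kernel is also symmetric.

Fix $t\in(a,2h]$. Choose one cell $P$ from each $H$-orbit, with stabilizer $H_P$, and set
$$\psi(gx)=\sum_{k\in H_P}e^{-td(x,ko)}\qquad(x\in P,\ g\in H).$$
This function is well defined, finite, positive and $H$-invariant. Lemma 2.1 gives $M_{\mathcal P}\psi\le\lambda\psi$ with $\lambda=C\ell^2e^{t\ell}$. Integrating
$$2u(x)u(y)\le u(x)^2\frac{\psi(y)}{\psi(x)}+u(y)^2\frac{\psi(x)}{\psi(y)}$$
against the kernel gives $\langle M_{\mathcal P}u,u\rangle\le\lambda\|u\|^2$.

For $u\ge0$ the hypothesis gives $\langle Mu,u\rangle\le2\,\mathbb E\langle M_{\mathcal P}u,u\rangle$. Since the kernel of $M$ is nonnegative, $\|M\|\le2\lambda$. Letting $t\downarrow a$, we obtain
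$$\|M\|\le C\ell^2e^{a\ell}.\tag{1}$$

Now take $u=\sum_{g\in H}1_{B(go,1)}$. Then $\|u\|^2=\int_{B(o,1)}u\,dm$, which is bounded in terms of the action of $G$ alone. By unfolding, $\langle M^nu,u\rangle$ is the sum over $g\in H$ of the measure of the set of chains $(x_0,\dots,x_n)$ with steps at most $\ell$, with $x_0\in B(o,1)$ and $x_n\in B(go,1)$.

If $d(o,go)\le n(\ell-c-2)$, then (Z2) gives points $o=z_0,\dots,z_n=go$ with steps at most $\ell-2$. Every choice of $x_i\in B(z_i,1)$ is then such a chain. Thus
$$\#\{g\in H:d(o,go)\le n(\ell-c-2)\}\le c^{n+1}\|u\|^2\|M\|^n.\tag{2}$$
Letting $n\to\infty$ gives $(\ell-c-2)\omega_H\le\log(c\|M\|)$. Now use (1) and $\omega_H\le h$. ∎

We also recover the familiar continuity under increasing unions (compare [Su]).

**Corollary 2.3.** *If $H_1\le H_2\le\cdots\le G$, then $\hat\omega(\bigcup_iH_i)=\sup_i\hat\omega(H_i)$.*

*Proof.* Let $a$ be the supremum. Apply (1) and (2) to $H_i$, with the one-cell partition and $n=1$. The number of $g\in H_i$ with $d(o,go)\le\ell-c-2$ is $O(\ell^2e^{a\ell})$, uniformly in $i$. The same bound therefore holds for the union. ∎

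### The two standard settings

Until Section 7 we use the following settings. In both, $h=\omega_G$.

- **(CC)** $G$ is non-elementary and convex-cocompact on $X$. Take $Z=G$ with counting measure, and $d(x,y)=1+|x^{-1}y|$ for $x\ne y$. Quasiconvexity of the orbit gives (Z2), and Coornaert's estimate $\#\{g:|g|\le r\}=O(e^{\omega_Gr})$ [Coo] gives (Z3).
- **(L)** $G$ is a torsion-free lattice acting on a rank-one symmetric space $\mathbb H$. Take $Z=\mathbb H$ with its volume, so that $h$ is the volume entropy. Parabolic subgroups have rate at most $h/2$ [CI]. Fix an equivariant Borel map $\pi:\mathbb H\to G$ such that $\pi(x)o$ is an orbit point nearest to $x$.

Fix a finite symmetric generating set $S$ of $G$.

**Lemma 2.4.** *In either setting, for every $\varepsilon>0$ there is $\eta>0$ with the following property. Let $H\le G$ and $a\ge h/2$. Suppose the set $G$ has a random $H$-partition of rate at most $a$ that separates each pair $\{g,gs\}$, $s\in S$, with probability at most $\eta$. Then $\omega_H\le a+\varepsilon$.*

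*Proof.* Choose $\ell$ with $\varepsilon_\ell\le\varepsilon$. In setting (CC), points at distance at most $\ell$ have word distance at most some $L$. So $\eta=1/(2L)$ works.

In setting (L), choose an invariant family of disjoint open horoballs with cocompact complement $\mathbb H_0$. The family is empty if $G$ is uniform. Put $f=d(\cdot,\mathbb H_0)$ and choose $r$ uniformly in $\{\ell+1,\dots,5\ell\}$. Partition $\{f>r\}$ according to the horoballs. Partition $\{f\le r\}$ by pulling back the given partition under $\pi$. This is a random $H$-partition of rate at most $a$.

Let $d(x,y)\le\ell$. The level $r$ separates $x$ from $y$ with probability at most $1/4$. If both have $f>r$, they share a horoball. If both have $f\le5\ell$, then $\pi(x)$ and $\pi(y)$ have word distance at most some $L=L(\ell)$. So Proposition 2.2 applies when $\eta=1/(4L)$. ∎

## 3. The greedy construction

Actions on trees are simplicial and without inversions.

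**Proposition 3.1.** *Assume (CC) or (L), and let $G$ act on a tree $T$. Let $N\lhd H\le G$, where $N$ acts trivially on $T$ and $H/N$ acts freely. Then every $s$ with $\hat\omega(N)<s<\omega_H$ is the growth rate of a subgroup of $H$.*

*Proof.* By Corollary 2.3 we may shrink $H$ so that the free group $F=H/N$ is finitely generated and still $\omega_H>s$. In particular $F\ne1$. Let $T_0$ be its minimal subtree. Then $\Theta=F\backslash T_0$ is a finite graph with fundamental group $F$.

Fix a vertex $v$ and let $p(g)$ be the projection of $gv$ to $T_0$. The map $p:G\to T_0$ is $H$-equivariant, and it is $\lambda$-Lipschitz for the word metric, for some $\lambda$.

A connected graph $\Gamma$ immersed in $\Theta$ determines a subgroup $\pi_1\Gamma\le F$ up to conjugacy. Let $w(\Gamma)$ be the value of $\hat\omega$ on its preimage in $H$. Then:

- $w$ is monotone under inclusion and continuous under increasing unions;
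- $w=\hat\omega(N)<s$ on trees;
- $w=\omega_H>s$ on finite covers of $\Theta$.

**Step 1: one digit has a small effect.** Let $e$ be a nonseparating edge of $\Gamma$. Suppose the vertices within distance $R$ of $e$ span a tree. We claim that
$$w(\Gamma)\le w(\Gamma-e)+\varepsilon(R),\tag{3}$$
where $\varepsilon(R)\to0$ as $R\to\infty$, independently of $\Gamma$ and $e$.

The covering $\hat\Gamma=\pi_1\Gamma\backslash T_0$ is obtained from $\Gamma$ by attaching trees. Choose $r$ uniformly in $\{1,\dots,R\}$. Delete the edges of $\hat\Gamma$ whose endpoints are at distances $r$ and $r+1$ from $e$. The component containing $e$ is a tree. Every other component lies in $\hat\Gamma-e$, which deformation retracts to $\Gamma-e$.

Lift the components to $T_0$ and pull the resulting partition back by $p$. This gives a random $K$-partition of $G$, where $K$ is the preimage of $\pi_1\Gamma$. Its rate is at most $w(\Gamma-e)$. It separates neighbours with probability at most $\lambda/R$. Lemma 2.4 proves (3).

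**Step 2: an alphabet with large tails.** Choose an oriented edge $b$ on an embedded cycle of $\Theta$. Since $F$ is residually finite, $\Theta$ has finite connected covers $\Theta_n$ with girth tending to infinity. Let $e_n$ be a lift of $b$ to $\Theta_n$. It is nonseparating. By (3), after discarding finitely many $n$, every graph $\Gamma_n=\Theta_n-e_n$ satisfies $w(\Gamma_n)>s$.

For each $n$, join the initial vertex of $e_n$ in $\Gamma_n$ to the terminal vertex of $e_{n+1}$ in $\Gamma_{n+1}$ by a new edge mapping to $b$. The result is a connected, locally finite graph $\Gamma$ immersed in $\Theta$.

Every embedded cycle of $\Gamma$ lies in some $\Gamma_n$, so only finitely many have any given length. Hence, for each $R$, all but finitely many edges of $\Gamma$ have a tree as their $R$-neighbourhood.

**Step 3: greedy choice.** Let $\Delta_0$ be a spanning tree of $\Gamma$. List the other edges, our digits, as $d_1,d_2,\dots$. If $w(\Delta_{j-1}\cup d_j)\le s$, set $\Delta_j=\Delta_{j-1}\cup d_j$. Otherwise reject $d_j$ and set $\Delta_j=\Delta_{j-1}$. The union $\Delta=\bigcup_j\Delta_j$ satisfies $w(\Delta)\le s$.

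Thus $\Delta$ contains no $\Gamma_n$, and infinitely many digits are rejected. For each $R$, some rejected digit $d_j$ has a tree as its $R$-neighbourhood. By (3),
$$s<w(\Delta_{j-1}\cup d_j)\le w(\Delta)+\varepsilon(R).$$
Hence $w(\Delta)=s$. Since $s>h/2$, the preimage of $\pi_1\Delta$ has growth rate $s$. ∎

**Corollary 3.2.** *Assume (CC) or (L). If $\phi:G\to A$ is a homomorphism to a RAAG, then $(\hat\omega(\ker\phi),h]\subset\operatorname{Spec}(G)$.*

*Proof.* We use the standard poly-free series of $A$; compare [HS]. Let $A_i$ be generated by the first $i$ of the $n$ standard generators. Let $\rho_i:A\to A_i$ be the retraction killing the others, and put $N_i=\ker(\rho_i\phi)$. Then $G=N_0\ge\dots\ge N_n=\ker\phi$.

The group $A_i$ is an HNN extension of $A_{i-1}$. The kernel of the retraction $A_i\to A_{i-1}$ meets every conjugate of $A_{i-1}$ trivially, so it acts freely on the Bass–Serre tree. Let $G$ act on this tree through $\rho_i\phi$. Then $N_i$ acts trivially and $N_{i-1}/N_i$ acts freely.

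Proposition 3.1, together with the subgroup $N_{i-1}$ itself, realizes every number in $(\hat\omega(N_i),\hat\omega(N_{i-1})]$. These intervals cover the required one. ∎

*Proof of Theorem A(1) and the first case of Theorem B.* Pass to a finite-index subgroup that embeds in a RAAG. It is torsion-free. Corollary 3.2 realizes $(h/2,h]$, and (LH) realizes $[0,h/2]$.

By Corollary 2.3, every rate above $h/2$ is a limit of rates of finitely generated subgroups. Together with (LH), this gives growth density. ∎

## 4. Quasiconvex subgroups

**Proposition 4.1.** *Assume (CC). Suppose that $G=U*_JV$, or that $G=U*_J$ and $V=U$, with $J$ quasiconvex and separable in $G$. Then the rates of quasiconvex subgroups are dense in $[\max\{\omega_U,\omega_V\},\omega_G]$.*

*Proof.* Let $T$ be the Bass–Serre tree, $e$ an edge with stabilizer $J$, and $v$ a vertex. Fix $\ell$. There is an integer $R$ such that, for $x,y,g\in G$,
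$$d(x,y)\le\ell\ \text{ and }\ ge\subset[xv,yv]\quad\Longrightarrow\quad d(x,gJ)\le R.\tag{4}$$
Indeed, the hypothesis leaves only finitely many possibilities for the edge $x^{-1}ge$.

By separability, there is a finite-index normal subgroup $H_0$ with $JH_0\cap B(1,2R+5\ell)\subset J$. Distinct cosets $gJ$ in the same $H_0$-orbit are then more than $2R+5\ell$ apart.

Let $E_1,\dots,E_n$ be the $H_0$-orbits of edges, and put $T_0=T$. Inductively, choose a component $T_i$ of $T_{i-1}-E_i$ whose stabilizer $H_i$ in $H_0$ has the largest growth rate. The maximum exists because the components of $T-(E_1\cup\dots\cup E_i)$ fall into finitely many $H_0$-orbits.

Collapsing these components shows that $H_i$ is a vertex group in a finite splitting of $H_0$ over quasiconvex subgroups. Such vertex groups are quasiconvex [Bow, Proposition 1.2]. The last group $H_n$ fixes a vertex of $T$. We claim that
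$$\hat\omega(H_{i-1})\le\hat\omega(H_i)+\varepsilon_\ell.\tag{5}$$

Let $E$ be the set of edges of $E_i$ in $T_{i-1}$. If $E$ is empty, then $H_i=H_{i-1}$. Otherwise put $f(x)=\min_{ge\in E}d(x,gJ)$, and choose $r$ uniformly in $\{R+1,\dots,R+2\ell\}$. Partition $\{f\le r\}$ into the disjoint $r$-neighbourhoods of these cosets. Partition $\{f>r\}$ according to the component of $T-E$ containing $xv$.

The group $H_{i-1}$ permutes the cells. Each cell stabilizer preserves a component of $T_{i-1}-E$, so the partition has rate at most $\omega(H_i)$.

If $d(x,y)\le\ell$, then with probability at least $1/2$ both points lie on the same side of the level $r$. They then share a cell: below the level by the choice of $H_0$, and above it by (4). Proposition 2.2 gives (5).

So the numbers $\hat\omega(H_i)$ descend from $h$ to at most $\max\{\omega_U,\omega_V,h/2\}$, in steps of at most $\varepsilon_\ell$. Let $\ell\to\infty$, and use (LH) below $h/2$. ∎

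*Proof of Theorem A(2).* After passing to finite index, $G$ is the fundamental group of a compact special cube complex. Cutting along hyperplanes gives a finite hierarchy of splittings that ends in trivial groups. All its vertex and edge groups are quasiconvex in $G$ [W]. Quasiconvex subgroups of $G$ are separable [HW], and so are separable in any intermediate subgroup.

Apply Proposition 4.1 inductively up the hierarchy. Its elementary members have growth rate zero and need no argument. ∎

## 5. Large arithmetic lattices

We prove the second case of Theorem B. Put $\mathbf G=\operatorname{Isom}(\mathbb H)^\circ$. After passing to finite index, $G<\mathbf G$ is torsion-free and has a surjection $\phi:G\to F_2$, with kernel $N$. Let $\nu$ be the invariant probability measure on $Y=G\backslash\mathbf G$.

We use two published results.

- For a strongly positively recurrent action, such as that of a rank-one lattice, a subgroup has full growth rate only if it is co-amenable [CDST]. Thus $\omega_N<h-\kappa$ for some $\kappa>0$.
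- For any sequence of distinct finite orbits in $Y$ of a Zariski-dense subgroup of $\mathbf G$, the uniform measures on the orbits converge weakly to $\nu$ [BQ, Corollaire 1.2].

The lattice $G$ is Zariski dense. Being arithmetic, it has dense commensurator, and hence infinitely many finite orbits in $Y$.

For a finite orbit $O=\{Gq_1,\dots,Gq_r\}$, let $G_O$ be the finite-index subgroup fixing $O$ pointwise. Let $N_O$ be the kernel of
$$G_O\to(F_2)^r,\qquad g\mapsto\big(\phi(q_igq_i^{-1})\big)_{i}.$$
The target is a RAAG. By Corollary 3.2 applied to $G_O$, and by (LH), the next proposition shows that the spectrum is full. Growth density then follows as in Section 3.

**Proposition 5.1.** *For every $\varepsilon>0$ there is a finite orbit $O$ with $\omega(N_O)\le h/2+\varepsilon$.*

*Proof.* Fix an integer $k>h/\kappa$, and let $\eta>0$. We construct a random $N_O$-partition of $G$ into finite sets that separates neighbours with probability at most $5\eta$. Lemma 2.4 then finishes the proof.

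**Set-up.** Define $\tau:\mathbf G\to F_2$ by $\tau(x)=\phi(\pi(xo))$. Then $\tau(gx)=\phi(g)\tau(x)$ for $g\in G$.

Call $x\in\mathbf G$ *thick* if $d(xo,Go)<R$. Choose $R$ so that the closed set $Y'\subset Y$ of non-thick points has $\nu(Y')<\eta/k$. There is $L$ such that $d_{F_2}(\tau(x),\tau(xs))\le L$ whenever $x$ is thick and $s\in S$.

Take an integer $M\ge kL/\eta$, $M\ge1$, and a uniformly random residue modulo $M$. In the Cayley tree of $F_2$, cut the edges between the spheres of radii $i$ and $i+1$ for all $i$ with that residue. The resulting partition $\mathcal Q$ has cells of diameter at most $2M$. It separates points at distance at most $L$ with probability at most $\eta/k$.

**Returns are rare.** For $g\in G$, let $E_g\subset Y$ consist of the points $Gx$ for which $x$ and $xg$ are thick and $d_{F_2}(\tau(x),\tau(xg))\le2M$. We claim that
$$\nu(\overline{E_g})=O(e^{-\kappa|g|}).\tag{6}$$

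Represent a point of $E_g$ by $x$ with $\pi(xo)=1$. Then $\pi(xgo)$ lies in one of finitely many cosets of $N$, independent of $g$. So, for some constant $R'$, the set $E_g$ lies in the image of the compact set
$$\{x\in\mathbf G:d(o,xo)\le R,\ d(xgo,No)\le R'\}.$$
Under Haar measure, given $xo$, the point $xgo$ is uniform on the sphere of radius $|g|$ about $xo$. Only $O(e^{(h-\kappa)|g|})$ of the $R'$-balls centred on $No$ meet this sphere. Each covers a proportion $O(e^{-h|g|})$ of it, as one sees by thickening the sphere to a shell of width one and comparing volumes. This proves (6).

Put $\Sigma=\{g\in G:\ell\le|g|\le\ell+\max_{s\in S}|s|\}$. It has $O(e^{h\ell})$ elements. Since $k\kappa>h$, we can fix $\ell$ with $\sum_{g\in\Sigma}\nu(\overline{E_g})^k<\eta$. By weak convergence, some finite orbit $O$ has uniform measure $\nu_O$ satisfying
$$\nu_O(Y')<\eta/k,\qquad\sum_{g\in\Sigma}\nu_O(E_g)^k<\eta.\tag{7}$$

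**The partition.** Choose $x_1,\dots,x_k$ uniformly from $\{q_1,\dots,q_r\}$, and copies $\mathcal Q_1,\dots,\mathcal Q_k$ of $\mathcal Q$, all independently. For $y\in G$ make the following definitions.

- The *colour* of $y$ is the tuple whose $j$th entry is the cell of $\mathcal Q_j$ containing $\tau(x_jy)$.
- The point $y$ is *admissible* if every $x_jy$ is thick.
- The point $y$ is *good* if it is admissible and no admissible point of $y\Sigma$ has the same colour.

For fixed $y$, the points $Gx_jy$ are independent and uniform in $O$. If $y$ and $yg$ are admissible and have the same colour, all these points lie in $E_g$. By (7), $y$ fails to be good with probability at most $2\eta$.

Keep a Cayley edge when its ends are good and have the same colour, and take the resulting components as cells. An edge is lost with probability at most $2\eta+2\eta+\eta$. Every cell is finite, because an infinite cell containing $y$ would meet $y\Sigma$, contradicting the goodness of $y$.

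Finally, $x_jnx_j^{-1}\in N$ for $n\in N_O$. Hence colours and admissibility are invariant under left multiplication by $N_O$, and $N_O$ permutes the cells. ∎

## 6. Kleinian groups of every dimension

We prove Theorem C. For convex-cocompact groups, the dimension of the limit set equals the growth rate [Su]. Fuchsian groups realize $[0,1]$, uniform lattices realize the positive integers, and every example extends to higher dimensions. So we may assume that $n\ge3$ and $n-2<s<n-1$. In particular, $s>(n-1)/2$.

There are virtually compact special uniform lattices in $\operatorname{Isom}(\mathbb H^n)$ [BHW]. By Theorem A(2), such a lattice contains a torsion-free convex-cocompact group $H$ with
$$s<\omega_H<n-1.$$
Being quasiconvex in the lattice, $H$ is itself virtually compact special [HW, §7]. We will take a subgroup of $H$ with rate slightly below $s$ and add reflections whose mirrors can move.

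**The family.** The group $H$ has nonempty domain of discontinuity. So there is a closed half-space $D$ such that $D$ and $\bigcup_{g\in H\setminus\{1\}}gD$ have disjoint closures in the closed ball. Take $o\in\partial D$.

For $g\ne1$, every geodesic from $D$ to $gD$ passes uniformly close to $o$, by compactness. By symmetry it also passes uniformly close to $go$. Hence, for some $C_0>0$,
$$d(D,gD)\ge|g|-C_0\qquad(g\in H).$$

Let $D_t\subset D$ be the half-space whose boundary meets the inward normal ray at $o$ orthogonally at distance $t$. For $y\in H$, let $\sigma_y$ be the reflection in $y\partial D_t$. Given $K\le H$ and a set $Y$ with $K\subset Y=KY\subset H$, put
$$\Gamma_t(K,Y)=\langle K,\ \sigma_y:y\in Y\rangle.$$

The half-spaces $yD_t$ are locally finite and uniformly separated. The reflections therefore generate a free product of groups of order two, with fundamental domain $\Omega_t=\mathbb H^n\setminus\bigcup_{y\in Y}\operatorname{int}(yD_t)$. The group $K$ preserves $\Omega_t$. So every element of $\Gamma_t(K,Y)$ is uniquely of the form
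$$x=\sigma_{y_1}\cdots\sigma_{y_j}k,\qquad k\in K,$$
with consecutive $y_i$ distinct.

Fold the geodesic $[o,xo]$ into $\Omega_t$. It becomes a path from $o$ to $ko$ that visits $y_1\partial D_t,\dots,y_j\partial D_t$ in order. Each visit requires crossing a slab of width $t$ twice. With $y_0=1$ and $y_{j+1}=k$, we get
$$|x|\ge2jt+\sum_{i=0}^j\big(|y_i^{-1}y_{i+1}|-C_0\big).\tag{8}$$

Put $t_0=C_0+1$. Suppose that $K$ is convex-cocompact and $K\backslash Y$ is finite. Then $\Gamma_t=\Gamma_t(K,Y)$ has the following properties for $t\ge t_0$.

**(a) $\Gamma_t$ is convex-cocompact.** It is generated by $K$ and the reflections indexed by a finite transversal for $K\backslash Y$. Writing the $y_i$ in this transversal shows that $x$ has word length $O(1+j+\sum_i|y_i^{-1}y_{i+1}|)$. By (8), this is $O(1+|x|)$.

**(b) $\omega(\Gamma_t)\to\omega_K$ as $t\to\infty$.** For $u>\omega_K$, the number $P=\sup_{y\in Y}\sum_{y'\in Y}e^{-u|y^{-1}y'|}$ is finite. By (8),
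$$\sum_{x\in\Gamma_t}e^{-u|x|}\le\sum_{j\ge0}e^{-2jut}(Pe^{uC_0})^{j+1},$$
which converges for large $t$.

**(c) $\omega(\Gamma_t)$ is continuous in $t$.** In Fermi coordinates about the normal line, the metric is $\cosh^2\!\rho\,dz^2+g_{\partial D}$, where $\rho$ is the distance to the line, and $D_t=\{z\ge t\}$. Rescale $z$ by $t'/t$ in each slab $y(D\setminus D_t)$, and use the identity elsewhere in $\Omega_t$. Extending by reflections gives an equivariant homeomorphism of $\mathbb H^n$ with bi-Lipschitz constant $\max\{t/t',t'/t\}$. The growth rates differ by at most this factor.

**A uniform gain.** We claim that there is $\beta\in(0,1)$ such that
$$\omega(\Gamma_{t_0}(K,H))\ge\omega_K+\beta\quad\text{for every infinite }K\le H.\tag{9}$$

Let $Ho$ be $C_1$-quasiconvex. Put $L=2C_1+1$ and $C_2=2C_1+2t_0$. Given $k\in K$, choose $y_i\in H$ for $1\le i\le|k|/L$, with $y_io$ within $C_1$ of the point at distance $iL$ along $[o,ko]$. These elements are distinct.

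For a set of indices $I=\{i_1<\dots<i_r\}$, the triangle inequality gives
$$|\sigma_{y_{i_1}}\cdots\sigma_{y_{i_r}}k|\le|k|+rC_2,$$
because $\sigma_y=y\sigma_1y^{-1}$ and $|\sigma_1|=2t_0$. Different pairs $(k,I)$ give different elements. Hence, for $0\le u\le n$,
$$\sum_{x\in\Gamma_{t_0}(K,H)}e^{-u|x|}\ge\sum_{k\in K}e^{-u|k|}(1+e^{-nC_2})^{|k|/L-1}.$$
This proves (9) with $\beta=L^{-1}\log(1+e^{-nC_2})$.

**Conclusion.** By Theorem A(2), choose a convex-cocompact $K\le H$ with $s-\beta<\omega_K<s$. By (9), the group $\Gamma_{t_0}(K,H)$ has rate greater than $s$. It is an increasing union of groups $\Gamma_{t_0}(K,Y)$ with $K\backslash Y$ finite.

Apply Corollary 2.3 inside $\Gamma_{t_0}(H,H)$, which is convex-cocompact by (a) and has $h/2\le(n-1)/2<s$. We obtain one such $Y$ with $\omega(\Gamma_{t_0}(K,Y))>s$. By (b) and (c), some $t>t_0$ gives $\omega(\Gamma_t(K,Y))=s$. This group is convex-cocompact by (a). ∎

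## 7. Many gaps

We prove Theorem D. Let $P$ be a torsion-free uniform lattice in $Sp(2,1)$, with a word length $\|\cdot\|$ of growth rate $\alpha$. It is hyperbolic, residually finite, and has property (T). By [CDS], there is $\theta\in[2/3,1)$ such that every infinite-index subgroup has rate at most $\theta\alpha$.

Choose positive integers $q_1<\dots<q_k$ with $q_1/q_k>\theta$, and put $a_i=\alpha/q_i$. Then
$$\theta a_1<a_k<\dots<a_1.$$
Let $G=P_0*P_1*\dots*P_k$, where $P_1,\dots,P_k$ are copies of $P$ and $P_0=\langle z\rangle$ is infinite cyclic with its usual length. Put $q_0=1$.

**An auxiliary graph.** For each coset $gP_i$, take a disjoint copy of its Cayley graph with every edge subdivided into $q_i$ edges. Add a vertex for each $g\in G$. Join it to its $k+1$ copies by paths of even length $L$, called *legs*. Let $Z_L$ be the vertex set, with counting measure, and write $\omega_L$ for growth rates in $Z_L$. The group $G$ acts freely and properly on $Z_L$.

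Every edge of a leg separates the graph, so (Z1) and (Z2) hold uniformly in $L$. Put $h=4a_1/3$, which exceeds the growth rate of each coset graph. In the sum $\sum_ye^{-hd(x,y)}$, the points reached from $x$ by crossing exactly $j$ complete legs contribute at most $C^{j+1}e^{-hLj}$. Here $C$ is independent of $x$ and $L$. Thus (Z3) also holds uniformly for large $L$.

For $H\le G$ put $b(H)=\sup_{g,i}\omega_L(H\cap gP_ig^{-1})$. By the choice of $\theta$,
$$b(H)\in[0,\theta a_1]\cup\{a_1,\dots,a_k\}.$$

Choose $r$ uniformly in $\{1,\dots,L\}$ and cut the $r$th edge of every leg. The components form a random $H$-partition of rate at most $b(H)$. Apply Proposition 2.2 with $\ell=L/2$, noting that $h/2\le\theta a_1$. Given $\varepsilon>0$, we can thus fix $L$ so that
$$\omega_L(H)\le\max\{b(H),\theta a_1\}+\varepsilon\quad\text{for all }H\le G.$$

**The generating set $S$.** Let $n$ be a large multiple of all the $q_i$, and put $S=\bigcup_i\{g\in P_i:0<q_i\|g\|\le n\}$. For a normal form $g=g_1\cdots g_r$ with $g_j\in P_{i_j}$,
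$$|g|_L=\sum_j\big(q_{i_j}\|g_j\|+2L\big),\qquad|g|_S=\sum_j\big\lceil q_{i_j}\|g_j\|/n\big\rceil.$$
So $|g|_L\le(n+2L)|g|_S$, and $\omega_S=n\omega_L$ on subgroups of the factors. Therefore
$$b(H)\le\omega_S(H)/n\le(1+2L/n)\,\omega_L(H).$$

For large $n$, the spectrum for $S$, divided by $n$, is contained in
$$[0,\theta a_1+2\varepsilon]\cup\bigcup_{i=1}^k[a_i,a_i+2\varepsilon].$$
It contains every $a_i$. For small $\varepsilon$, it therefore has at least $k$ gaps.

**The generating set $S'$.** Take the original generators of $P_1,\dots,P_k$, together with all $z^j$ for $0<|j|\le M$. The rate of $U=P_1*\dots*P_k$ is independent of $M$. If $p$ is a generator of $P_1$, the words $z^{j_1}pz^{j_2}p\cdots$ show that $\omega_G\ge\frac12\log M$. So $\omega_U\le\omega_G/2$ for large $M$.

The group $G=U*\mathbb Z$ is residually finite, so its trivial subgroup is separable. Proposition 4.1 and (LH) give growth density for $S'$. ∎
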